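\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial_t}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\EE}{\mathcal{E}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Null Controllability for a parabolic equation with coefficients jumping across a nonsmooth interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
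\maketitle

\begin{abstract}
We consider a parabolic equation whose diffusion matrix is anisotropic, depends on time and jumps across an interface. The interface can be any closed $C^1$ hypersurface, the boundary of any convex body or, in the plane, any polygon. No condition is imposed on the sign or the size of the jump. We prove null controllability in any time $T$ from any nonempty open set, at a cost $\exp(CT^{-1-\varepsilon})$ for every $\varepsilon>0$. The proof combines Carleman estimates that stop just short of the interface, with weights built from an almost convex defining function, and a blow-up argument in the remaining layer. We also obtain the controllability to trajectories of a semilinear equation.
\end{abstract}

{\bf AMS} 93B05, 93B07, 35K10, 35B60, 35R05.

\section{Introduction}

This article deals with the control of heat conduction in a composite body whose inclusions may have corners, edges or a merely $C^1$ boundary. Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with $C^1$ boundary, and let $S\subset\Omega$ be a compact Lipschitz hypersurface without boundary, not necessarily connected. A typical example is the surface of a cube placed inside a ball. We study the system
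\begin{equation}\label{control}
\begin{cases}
\rho\,\pt y-\Div(A\nabla y+by)+cy=\mathbf 1_\omega f,&\text{in }(0,T)\times(\Omega\setminus S),\\
[y]=0,\quad[(A\nabla y+by)\cdot\nu]=0,&\text{on }(0,T)\times S,\\
y=0,&\text{on }(0,T)\times\partial\Omega,\\
y(0)=y_0,&\text{in }\Omega.
\end{cases}
\end{equation}
Here $f$ is the control, $\omega\subset\Omega$ is a nonempty open set, $\nu$ is a unit normal and $[\,\cdot\,]$ denotes the jump across $S$. The heat capacity $\rho(x)$ and the conductivity matrix $A(t,x)$ are Lipschitz on each side of $S$, and $b$, $c$ are bounded. The Dirichlet condition may be replaced by $(A\nabla y+by)\cdot\nu=0$.

\begin{definition}
System \eqref{control} is \textbf{null controllable} at time $T>0$ if every $y_0\in L^2(\Omega)$ admits a control $f\in L^2((0,T)\times\omega)$ for which $y(T)=0$.
\end{definition}

The set $\omega$ may lie inside a single material. The other materials are then reached only through the transmission conditions on $S$.

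For regular coefficients, null controllability is due to Lebeau and Robbiano \cite{LebR} and to Fursikov and Imanuvilov \cite{FI}. Nonsmooth outer boundaries are considered in \cite{AEWZ}. In one space dimension, jumps are treated in \cite{BDL}, and bounded measurable time-independent coefficients in \cite{AE}.

In higher dimensions, Doubova, Osses and Puel \cite{DOP} obtained null controllability for a scalar conductivity and a regular interface, under a monotonicity condition on the jump. Le Rousseau and Robbiano \cite{LR1,LR2} removed the monotonicity condition by a microlocal analysis at a smooth interface. Anisotropic jumps were treated for elliptic operators by Le Rousseau and Lerner \cite{LL}, and with Lipschitz coefficients and a $C^{1,1}$ interface in \cite{DFLVW}; see also \cite{CW} for the resulting propagation of smallness. Francini and Vessella \cite{FV} proved a local Carleman estimate for anisotropic parabolic operators at a regular interface, under a weaker time regularity than the one assumed here.

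The proofs that allow arbitrary jumps flatten the interface and estimate the traces of the solution on it. This requires bounded curvature if the flattened coefficients are to be Lipschitz, so that corners and general $C^1$ interfaces are excluded. To our knowledge, null controllability from an arbitrary open set was not known for a $C^1$ interface or for a general convex inclusion, even when $A$ is scalar and piecewise constant. We prove it for a class of interfaces that contains both, with general matrices $A$.

\subsection{General setting}

The connected components $\Omega_1,\dots,\Omega_J$ of $\Omega\setminus S$ are called \emph{phases}. All functions are real valued. We fix $M\geq1$ and assume that $A$ is symmetric and
\begin{equation}\label{coef}
\begin{gathered}
M^{-1}\leq\rho\leq M,\qquad M^{-1}I\leq A\leq MI,\qquad |b|\leq M,\qquad |c|\leq M\quad\text{in }\R\times\Omega,\\
\rho=\rho(x)\text{ and }A=A(t,x)\text{ are $M$-Lipschitz on each set }\R\times\Omega_j.
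\end{gathered}
\end{equation}
Coefficients given for $0<t<T$ can always be extended to $t\in\R$ with these bounds. We put $V=H^1_0(\Omega)$ for the Dirichlet condition and $V=H^1(\Omega)$ for the flux condition. Equations are understood in the weak sense, with test functions in $V$; this encodes the conditions on $S$ and on $\partial\Omega$.

Our geometric hypothesis uses the following notion from \cite{NLT}.

\begin{definition}
A Lipschitz function $h:\R^{n-1}\to\R$ is \textbf{approximately convex} at a point if, for every $\varepsilon>0$, there is a ball centered at that point in which
\begin{equation}\label{ac}
h(sy+(1-s)z)\leq sh(y)+(1-s)h(z)+\varepsilon s(1-s)|y-z|\qquad\text{for all $y,z$ and }s\in[0,1].
\end{equation}
The interface $S$ is \textbf{admissible} if, near each of its points and in suitable orthonormal coordinates, it is the graph $\{x_n=h(x')\}$ of a Lipschitz function that is approximately convex at every point of the coordinate patch.
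\end{definition}

\begin{remark}
Convex functions and $C^1$ functions are approximately convex, and the property is stable under finite sums and maxima. The direction of the $x_n$-axis may change from one chart to another. Hence the following interfaces, and finite disjoint unions of them, are admissible:
\begin{enumerate}
\item closed hypersurfaces of class $C^1$, with no assumption on the modulus of continuity of the normal;
\item boundaries of arbitrary convex bodies, such as polyhedra, cylinders and cones;
\item piecewise $C^1$ Jordan curves without cusps in the plane, with both salient and re-entrant corners. At a corner, $h(x_1)$ is the sum of a positive multiple of $|x_1|$ and a $C^1$ function.
\end{enumerate}
\end{remark}

We say that $x_0\in\partial\Omega_j$ is \emph{accessible from $\Omega_j$} if, in orthonormal coordinates centered at $x_0$, the phase $\Omega_j$ coincides near $0$ with $\{x_n<h(x')\}$, where $h$ is Lipschitz on $\R^{n-1}$, vanishes at $0$ and is approximately convex at $0$. For instance, every boundary point of a convex inclusion is accessible from the outside.

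We now define the function on which our weights are built. Let $L\geq1$ be a Lipschitz constant of $h$, and let $\jmath\geq0$ be a smooth function with integral one, supported in the unit ball of $\R^{n-1}$. We set
\begin{equation}\label{defsigma}
H(x',s)=\int h\Big(x'-\frac{s}{2L}\,y\Big)\jmath(y)\,dy-s,\qquad H(x',\sigma(x))=x_n.
\end{equation}
The second equation determines $\sigma(x)$, which is a regularized distance in the sense of Lieberman \cite{Lie}; see Proposition \ref{prop:sigma}. For a small length $\ell$, a small exponent $\alpha$ and large constants $K,\Lambda$, the weights on the two sides are
\begin{equation}\label{weights}
\varphi_+=\Lambda\Big(\frac{\sigma}{\ell}\Big)^{1+\alpha}-\tau|x|^2\quad(\sigma>0),\qquad
\varphi_-=-K\Big(\frac{|\sigma|}{\ell}\Big)^{1-\alpha}-\tau|x|^2\quad(\sigma<0),
\end{equation}
where $\tau=\ell^{\alpha-1}$.

\begin{remark}
Weights that are functions of a convex defining function of an inclusion, namely its Minkowski functional, were used in \cite{BMO,BM} for wave and Schr\"odinger equations with a smooth strongly convex interface. The use of very different slopes on the two sides goes back to \cite{LR1,LL}. Here the Hessian of $\sigma$ is unbounded near $S$, but it is almost nonnegative. The powers $1\pm\alpha$ compensate for its negative part.
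\end{remark}

\subsection{Main results}

Our first result is an estimate with a large parameter $k$. It concerns the equation
\begin{equation}\label{eqv}
\rho\,(\pt v+\beta(t)v)-\Div(A\nabla v)+b\cdot\nabla v+cv=F\quad\text{in }\R\times\Omega,
\end{equation}
under the assumptions
\begin{equation}\label{hypv}
\begin{gathered}
k\geq1,\qquad\beta\text{ is Lipschitz},\qquad|\beta|\leq k^2,\qquad|\beta'|\leq k^3,\\
F\in L^2(\R\times\Omega),\qquad v\in L^2(\R;V)\text{ has compact support in }t.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:estimate}
Let $S$ be admissible, let $\omega\subset\Omega$ be a nonempty open set, and let $\gamma_0\in(1,2)$. There exists $k_0=k_0(\Omega,S,\omega,M,\gamma_0)$ such that, whenever \eqref{coef}, \eqref{eqv} and \eqref{hypv} hold with $k\geq k_0$,
\begin{equation}\label{main}
\|v\|_{L^2(\R\times\Omega)}\leq\exp(k^{\gamma_0})\left(\|v\|_{L^2(\R\times\omega)}+\|F\|_{L^2(\R\times\Omega)}\right).
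\end{equation}
\end{theorem}

Since $\gamma_0<2$, the loss in \eqref{main} is smaller than the gain provided by a Gaussian weight in time. This leads to our controllability result.

\begin{theorem}\label{thm:control}
Let $S$ be admissible, let $\omega\subset\Omega$ be a nonempty open set, and assume \eqref{coef}. Then system \eqref{control} is null controllable at every time $T>0$. Moreover, for every $\varepsilon>0$ there exists $C=C(\Omega,S,\omega,M,\varepsilon)$ such that the control can be chosen with
\begin{equation}\label{cost}
\|f\|_{L^2((0,T)\times\omega)}\leq C\exp\left(CT^{-1-\varepsilon}\right)\|y_0\|_{L^2(\Omega)}.
\end{equation}
\end{theorem}

The bound is uniform over time-dependent potentials satisfying \eqref{coef}, so it also applies to the semilinear equation
\begin{equation}\label{semi}
\rho\,\pt y-\Div(A\nabla y)+\Psi(y)=\mathbf 1_\omega f,\qquad y(0)=y_0,
\end{equation}
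with the same interface and boundary conditions.

\begin{corollary}\label{cor:semi}
Under the hypotheses of Theorem \ref{thm:control}, let $\Psi\in C^1(\R)$ have a bounded derivative. Let $\bar y$ be a solution of \eqref{semi} with zero control and initial state in $L^2(\Omega)$. For every $T>0$ and $y_0\in L^2(\Omega)$ there exists $f\in L^2((0,T)\times\omega)$ such that $y(T)=\bar y(T)$.
\end{corollary}

\begin{remark}
For the ordinary heat equation the cost is in general of order $\exp(C/T)$, see \cite{FZ}, so the exponent in \eqref{cost} is optimal up to $\varepsilon$. We do not know whether $\varepsilon$ can be removed. The constants are not explicit, because one step uses compactness.
\end{remark}

\begin{remark}
We do not treat all Lipschitz interfaces. For example, a saddle-shaped vertex of a polyhedron in $\R^3$ is not admissible. Interfaces that meet each other or meet $\partial\Omega$ are not covered either.
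\end{remark}

Section \ref{sec:aux} recalls the well-posedness theory and establishes the geometric and local estimates that we need. Theorem \ref{thm:estimate} is proved in Section \ref{sec:proof}. Theorem \ref{thm:control} and Corollary \ref{cor:semi} are deduced from it in Section \ref{sec:control}.

\section{Existence of solutions and auxiliary estimates}\label{sec:aux}

\subsection{Existence and energy estimates}

We apply the variational theory of parabolic equations \cite[Chapter 3]{LM} to the triple $V\subset L^2(\Omega,\rho\,dx)\subset V'$. It shows that \eqref{control} has a unique solution $y\in C([0,T];L^2(\Omega))\cap L^2(0,T;V)$, with $\rho\pt y\in L^2(0,T;V')$. The same holds for the adjoint equation, which after a reversal of time has the form
\begin{equation}\label{adjoint}
\rho\,\pt u-\Div(A\nabla u)+b\cdot\nabla u+cu=0,
\end{equation}
with coefficients that still satisfy \eqref{coef}. The energy identity and Gronwall's lemma give
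\begin{equation}\label{dissip}
\|u(t)\|_{L^2(\Omega)}\leq C(M)\|u(s)\|_{L^2(\Omega)}\qquad\text{for }0\leq t-s\leq1.
\end{equation}

For a solution of \eqref{eqv}--\eqref{hypv} we use the densities
\[
m_0(x)=\int_\R v^2dt,\qquad m_1(x)=\int_\R|\nabla v|^2dt,\qquad m=m_0+m_1,\qquad m_F(x)=\int_\R F^2dt.
\]
These densities, as well as $v$, $\nabla v$ and $F$, are extended by zero outside $\Omega$. Let $\zeta(x)$ be a Lipschitz function. Testing \eqref{eqv} with $\zeta^2v$, we obtain
\begin{equation}\label{cacc}
\int\zeta^2m_1\leq C(M)\int\left((k^2\zeta^2+|\nabla\zeta|^2)m_0+\zeta^2m_F\right).
\end{equation}
Inside each phase the leading coefficients are Lipschitz. By interior regularity, $\pt v$ and $D^2v$ are locally square integrable there.

\subsection{Geometry of the interface}

\begin{proposition}\label{prop:geom}
Let $S$ be admissible. Then:
\begin{enumerate}
\item There are finitely many phases, and each of them is a Lipschitz domain.
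\item Every point of $S\cup\partial\Omega$ is accessible from some phase.
\item Any two phases are joined by a finite chain of phases in which consecutive members share a boundary point that is accessible from both.
\end{enumerate}
\end{proposition}

\begin{proof}
By compactness $S$ has finitely many components. By the Jordan--Brouwer theorem, each of them separates two distinct phases. This gives the first assertion. The second follows from the definitions, since $\partial\Omega$ is $C^1$.

As $\Omega$ is connected, the third assertion holds if every component of $S$ contains a point accessible from both sides. Take a chart and, by Rademacher's theorem, a point where $h$ is differentiable. It suffices to show that $-h$ is approximately convex there. After a translation and the subtraction of an affine function, we may assume that $h(y)=o(|y|)$ at $0$.

Given $\varepsilon>0$, choose $r$ such that \eqref{ac} and $|h|\leq\varepsilon r$ hold for $|y|<3r$. Let $y\neq z$ with $|y|,|z|<r$. Put $s=|z-y|/(2r)$ and $w=y+(z-y)/s$. Then $|w|<3r$ and $z=sw+(1-s)y$, so
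\[
h(z)-h(y)\leq s\,(h(w)-h(y))+2\varepsilon rs\leq2\varepsilon|z-y|.
\]
Thus $h$ is $2\varepsilon$-Lipschitz near $0$. Hence $-h$ satisfies \eqref{ac} near $0$ with $4\varepsilon$ in place of $\varepsilon$.
\end{proof}

\begin{proposition}\label{prop:sigma}
Let $h$ be $L$-Lipschitz and approximately convex at $0$, with $h(0)=0$. Then \eqref{defsigma} defines a Lipschitz function $\sigma:\R^n\to\R$ that has the sign of $h(x')-x_n$ and satisfies $2/3\leq-\partial_n\sigma\leq2$. On $\{\sigma\neq0\}$ it is smooth and
\begin{equation}\label{dersigma}
|D^i\sigma|\leq C|\sigma|^{1-i},\qquad i=1,2,3,
\end{equation}
with $C=C(n,L)$. Moreover, there is a function $\varepsilon(r)$, tending to $0$ as $r\to0$, such that
\begin{equation}\label{convsigma}
D^2\sigma(\xi,\xi)\geq-\frac{\varepsilon(r)}{|\sigma|}|\xi|^2\qquad\text{for }|x|<r,\ \sigma(x)\neq0,\ \xi\in\R^n.
\end{equation}
\end{proposition}

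\begin{proof}
The function $H$ is Lipschitz, $H(x',0)=h(x')$ and $-3/2\leq\partial_sH\leq-1/2$. This gives the existence of $\sigma$ and its first properties. For $s\neq0$, the first derivatives of $H+s$ are convolutions of $\nabla h$ with smooth kernels at scale $|s|/(2L)$. Hence $|D^iH|\leq C|s|^{1-i}$ for $1\leq i\leq3$, and \eqref{dersigma} follows by implicit differentiation.

Fix $0<\varepsilon\leq1/4$. Let $z=(x',s)$ be close to $0$ with $s\neq0$, let $\Xi$ be a unit vector, and put $t=\sqrt\varepsilon\,|s|$. The argument of $h$ in \eqref{defsigma} is linear in $z$. Therefore \eqref{ac}, applied to midpoints, gives
\[
H(z+t\Xi)+H(z-t\Xi)-2H(z)\geq-C\varepsilon t.
\]
By Taylor's formula,
\[
D^2H(z)(\Xi,\Xi)\geq-\frac{C\varepsilon}{t}-\frac{Ct}{s^2}\geq-\frac{C\sqrt\varepsilon}{|s|}.
\]
Finally, we differentiate $H(x',\sigma(x))=x_n$ twice in the direction $\xi$. This yields
\[
|\partial_sH|\,D^2\sigma(\xi,\xi)=D^2H(\tilde\xi,\tilde\xi),\qquad\tilde\xi=(\xi',\nabla\sigma\cdot\xi),
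\]
and \eqref{convsigma} follows.
\end{proof}

\subsection{A Carleman estimate inside the phases}

We put $a=A/\rho$, $\vartheta=M^{-2}$ and $\varepsilon_0=\vartheta^6/4$, so that $\vartheta I\leq a\leq\vartheta^{-1}I$. The next estimate comes from the classical conjugation argument of \cite{FI}. We give the proof because our weights vary on a scale $d(x)$ that becomes small near $S$.

\begin{proposition}\label{prop:carleman}
Let $G$ be an open subset of a phase. Let $\varphi\in C^3(G)$ satisfy $g:=|\nabla\varphi|>0$, and put $\nn=\nabla\varphi/g$. Let $d:G\to(0,\infty)$ be locally Lipschitz, and let $\chi\in C^2_c(G)$ with $0\leq\chi\leq1$. Assume that, in $G$,
\begin{gather}
|\nabla d|\leq C_0,\quad|D^2\varphi|\leq C_0\frac gd,\quad|D^3\varphi|\leq C_0\frac g{d^2},\quad|\nabla\chi|\leq C_0g,\quad|D^2\chi|\leq C_0g^2,\label{H1}\\
D^2\varphi(\xi,\xi)\geq\frac gd\left((\nn\cdot\xi)^2-\varepsilon_0|\xi|^2\right)\quad\text{for all }\xi\in\R^n.\label{H2}
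\end{gather}
There exist $C,C_1\geq1$, depending only on $n,M,C_0$, with the following property. If
\begin{equation}\label{H3}
d\leq1/C_1,\qquad gd\geq C_1,\qquad g\geq C_1k\quad\text{in }G,
\end{equation}
then every solution of \eqref{eqv}--\eqref{hypv} satisfies
\begin{equation}\label{carleman}
\int\chi^2e^{2\varphi}\frac gd\,(m_1+g^2m_0)\leq C\int_{\supp\nabla\chi}e^{2\varphi}g^2(m_1+g^2m_0)+C\int\chi^2e^{2\varphi}m_F.
\end{equation}
\end{proposition}

\begin{proof}
Let $P=\pt+\beta-\Div(a\nabla\,\cdot\,)$. For $z\in C^\infty_c(\R\times G)$ we set $w=e^\varphi z$ and
\[
X=a\nabla\varphi,\qquad q=X\cdot\nabla\varphi,\qquad\mu=\vartheta^3g/d,\qquad p=\operatorname{tr}(aD^2\varphi)+\mu.
\]
By \eqref{H1} and $d\leq1$, we have $p-\Div X=\mu+O(g)$ and $|\nabla p|\leq Cg/d^2$. Moreover,
\[
e^\varphi Pz=P_1w+P_2w+(\Div X-p)w,
\]
where
\[
P_1w=-\Div(a\nabla w)+(\beta-q)w,\qquad P_2w=\pt w+2X\cdot\nabla w+pw.
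\]
We integrate by parts in $\R\times G$, summing over repeated indices:
\begin{align*}
\iint P_1w\,\pt w&=-\frac12\iint\left(\pt a\,\nabla w\cdot\nabla w+(\beta'-\pt q)w^2\right),\\
\iint P_1w\;2X\cdot\nabla w&=\iint\left(2a^{ij}\partial_iX^l\,\partial_jw\,\partial_lw-(\Div X)\,a\nabla w\cdot\nabla w-X^l\partial_la^{ij}\,\partial_iw\,\partial_jw\right)\\
&\qquad+\iint\left(X\cdot\nabla q-(\beta-q)\Div X\right)w^2,\\
\iint P_1w\,pw&=\iint\left(p\,a\nabla w\cdot\nabla w+p(\beta-q)w^2+w\,a\nabla w\cdot\nabla p\right).
\end{align*}
The sum of these three identities is
\[
\iint P_1wP_2w=\iint\left(2D^2\varphi(a\nabla w,a\nabla w)+\mu\,a\nabla w\cdot\nabla w\right)+\iint\left(2D^2\varphi(X,X)-\mu q\right)w^2+\mathcal R,
\]
with
\[
|\mathcal R|\leq C\iint\left(g\,(|\nabla w|^2+g^2w^2)+\Big(k^2\frac gd+k^3\Big)w^2+\frac g{d^2}|w||\nabla w|\right).
\]
We have $\nn\cdot X\geq\vartheta g$, $|X|\leq g/\vartheta$ and $q\leq g^2/\vartheta$. Hence \eqref{H2} and the choice of $\varepsilon_0$ give
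\[
2D^2\varphi(a\xi,a\xi)+\mu\,a\xi\cdot\xi\geq\frac{\vartheta^4}2\,\frac gd\,|\xi|^2,\qquad
2D^2\varphi(X,X)-\mu q\geq\Big(\vartheta^2-\frac{\vartheta^4}2\Big)\frac{g^3}d\geq\frac{\vartheta^4}2\,\frac{g^3}d.
\]
Let $\mathcal I=\iint(g/d)(|\nabla w|^2+g^2w^2)$. By \eqref{H3}, both $|\mathcal R|$ and $\iint(\Div X-p)^2w^2$ are at most $C\mathcal I/C_1$. For $C_1$ large it follows that $\mathcal I\leq C\iint e^{2\varphi}|Pz|^2$. Since $e^\varphi\nabla z=\nabla w-w\nabla\varphi$, we obtain
\[
\iint e^{2\varphi}\frac gd\,(|\nabla z|^2+g^2z^2)\leq C\iint e^{2\varphi}|Pz|^2.
\]
By density we may take $z=\chi v$. Equation \eqref{eqv} and \eqref{H1} imply
\[
|P(\chi v)|\leq C\chi\,(|F|+|v|+|\nabla v|)+C\,\mathbf 1_{\supp\nabla\chi}\,(g|\nabla v|+g^2|v|).
\]
We now write $\chi\nabla v=\nabla(\chi v)-v\nabla\chi$ and use $C_1^2\leq g/d\leq g^2$. The terms $\chi|v|$ and $\chi|\nabla v|$ are absorbed when $C_1$ is large, and \eqref{carleman} follows.
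\end{proof}

\subsection{Unique continuation at small scales}

Let $x_0=0$ be accessible from a phase, and let $\sigma$ be the associated function. We write $B_r$ for the ball of radius $r$ centered at $0$. We fix $r_0>0$ such that $B_{r_0}\cap\{\sigma>0\}$ lies in that phase, while $B_{r_0}\cap\{\sigma<0\}$ lies in another phase (if $x_0\in S$) or outside $\overline\Omega$ (if $x_0\in\partial\Omega$). We put
\[
Z(y',s)=\{x:\ |x'-y'|<s,\ |\sigma(x)|<s\},\qquad\EE_\ell=m_0+\ell^2m_1.
\]
The following proposition is the only place, apart from the energy estimates, where the transmission and boundary conditions are used.

\begin{proposition}\label{prop:layer}
For every $\eta>0$ there exist $C_\eta,\delta_\eta>0$, depending only on $\eta$, $M$ and the chart, with the following property. If $k\ell\leq\delta_\eta$ and $Z(y',4\ell)\subset B_{r_0}$, then every solution of \eqref{eqv}--\eqref{hypv} satisfies
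\begin{equation}\label{layer}
\int_{Z(y',2\ell)}\EE_\ell\leq\eta\int_{Z(y',4\ell)}\EE_\ell+C_\eta\int_{Z(y',4\ell)\cap\{\sigma>\ell\}}\EE_\ell+C_\eta\ell^4\int_{Z(y',4\ell)}m_F.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove, uniformly in $t_0$, the inequality in which the time integrals are taken over $|t-t_0|<\ell^2$ on the left and over $|t-t_0|<2\ell^2$ on the right. Integration in $t_0$ then gives \eqref{layer} with $2\eta$ in place of $\eta$.

Suppose that this local inequality fails for some $\eta$, with $C_\eta=i$ and $k_i\ell_i\leq1/i$, for every integer $i\geq1$. We translate the point $(t_0,y',h(y'))$ to the origin, and rescale space by $\ell_i$ and time by $\ell_i^2$. Let $\sigma_i$ be the rescaled version of $\sigma/\ell_i$, and let
\[
Q^i_s=\{|t|<s/2,\ |x'|<s,\ |\sigma_i|<s\}.
\]
After normalization we obtain functions $v_i$ such that
\begin{equation}\label{norm}
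\iint_{Q^i_4}(v_i^2+|\nabla v_i|^2)=1,\qquad\iint_{Q^i_2}(v_i^2+|\nabla v_i|^2)\geq\eta,\qquad\iint_{Q^i_4\cap\{\sigma_i>1\}}v_i^2\to0.
\end{equation}
They solve $\rho_i\pt v_i-\Div(A_i\nabla v_i)=f_i$ in the part of $Q^i_4$ that corresponds to $\Omega$, and $\|f_i\|_{L^2(Q_4^i)}\to0$. Indeed, the rescaled source tends to zero, and the rescaled coefficients $\beta$, $b$, $c$ are $O(k_i^2\ell_i^2)$, $O(\ell_i)$, $O(\ell_i^2)$.

The maps $x\mapsto(x',\sigma_i(x))$ are uniformly bi-Lipschitz. Along a subsequence, $\sigma_i$ converges locally uniformly to a function $\sigma_\infty$ with the same property. We define $Q_s^\infty$ from $\sigma_\infty$. The time slices of $Q_4^\infty$ and of $Q_4^\infty\cap\{\sigma_\infty>0\}$ are connected, and $\{\sigma_\infty=0\}$ has measure zero. On each side of the interface the coefficients oscillate by $O(\ell_i)$. So we may assume that they converge to constants $\rho_\pm,A_\pm$ on $\{\pm\sigma_\infty>0\}$; in the boundary case only the positive side is present.

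Away from $\{\sigma_\infty=0\}$, the functions $v_i$ are locally bounded in $L^2_tH^1_x$ and $\pt v_i$ is locally bounded in $L^2_tH^{-1}_x$. The Aubin--Lions lemma gives local compactness in $L^2$ there. The one-dimensional Sobolev inequality in the variable $\sigma_i$, applied on each side, gives
\[
\iint_{Q_4^i\cap\{|\sigma_i|<\delta\}}v_i^2\leq C\delta\qquad(0<\delta<1).
\]
Hence a subsequence of $v_i$ converges in $L^2_{\rm loc}(Q_4^\infty)$ to a function $v_\infty$.

On $\{\sigma_\infty>0\}$, the limit solves a heat equation with constant coefficients, so it is real analytic in $x$. It vanishes on $\{\sigma_\infty>1\}$ by \eqref{norm}, and therefore on $\{\sigma_\infty>0\}$. In the boundary case this means that $v_\infty=0$.

In the interface case, $\nabla v_i$ converges weakly in $L^2_{\rm loc}(Q_4^\infty)$, and $v_\infty$ is a weak solution in $Q_4^\infty$ of the equation with coefficients $\rho_\pm,A_\pm$. Both $v_\infty$ and $\nabla v_\infty$ vanish almost everywhere on $\{\sigma_\infty\geq0\}$. Thus $v_\infty$ is also a weak solution of $\rho_-\pt v_\infty=\Div(A_-\nabla v_\infty)$ in the whole of $Q_4^\infty$. By analyticity in $x$, again $v_\infty=0$.

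In both cases $\iint_{Q^i_3}v_i^2\to0$. We test the equation with $\zeta_i^2v_i$, where the functions $\zeta_i$ are uniformly Lipschitz, equal to $1$ on $Q^i_2$ and equal to $0$ outside $Q_3^i$. This gives
\[
\iint_{Q^i_2}|\nabla v_i|^2\leq C\iint_{Q^i_3}(v_i^2+f_i^2)\to0,
\]
which contradicts \eqref{norm}.
\end{proof}

\section{Proof of Theorem \ref{thm:estimate}}\label{sec:proof}

We argue by contradiction and divide the argument into six steps.

\medskip\noindent$\bullet$ {\bf Step 1: Setting.}

If the theorem is false, there is a sequence $k\to\infty$ and, for each $k$ in it, a set of coefficients and a solution of \eqref{eqv}--\eqref{hypv} such that
\begin{equation}\label{contra}
\int_\Omega m_0=1,\qquad\int_\omega m_0+\int_\Omega m_F\leq\exp(-2k^{\gamma_0}).
\end{equation}
We omit the index $k$. All estimates below hold for large $k$, and $k^C$ denotes a fixed power of $k$. By \eqref{cacc} with $\zeta=1$,
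\begin{equation}\label{global}
\int_\Omega m\leq Ck^2.
\end{equation}

For $\gamma\in(1,\gamma_0)$, we say that a set, possibly depending on $k$, is \emph{$\gamma$-small} if the integral of $m$ over it is at most $\exp(-k^\gamma)$ for all large $k$. A phase is \emph{observed} if, for every $\gamma\in(1,\gamma_0)$, it contains a $\gamma$-small ball independent of $k$. By \eqref{contra} and \eqref{cacc} with $\zeta$ supported in $\omega$, any phase that meets $\omega$ is observed.

\medskip\noindent$\bullet$ {\bf Step 2: Estimates inside a phase.}

Let $\Omega_j$ be observed and let $\gamma\in(1,\gamma_0)$. We claim that there is $\kappa>0$ such that
\begin{equation}\label{interior}
\{x\in\Omega_j:\ \dist(x,\partial\Omega_j)\geq k^{-\kappa}\}\quad\text{is $\gamma$-small.}
\end{equation}

We first prove a three-ball inequality. There are $\theta\in(0,1)$ and $s_0\in(0,1)$ such that, for large $k$, if $B(y,4s)\subset\Omega_j$, $k^{-1}\leq s\leq s_0$ and $k^\gamma\leq E\leq k^{\gamma_0}$, then
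\begin{equation}\label{three}
\int_{B(y,s)}m\leq e^{-E}\quad\Longrightarrow\quad\int_{B(y,2s)}m\leq e^{-\theta E}.
\end{equation}
Fix an integer $N\geq1/\varepsilon_0$. On the annulus $G=\{s/4<|x-y|<4s\}$ we take
\[
\varphi=\lambda\Big(\frac s{|x-y|}\Big)^N,\qquad\lambda=4^{-N-1}E,\qquad d=\frac{|x-y|}{N+2}.
\]
Then $g$ is comparable to $\lambda/s$, and $D^2\varphi=(g/d)\big(\nn\otimes\nn-(N+2)^{-1}I\big)$. Let $\chi$ be a standard cut-off function supported in $G$ and equal to $1$ for $s/2\leq|x-y|\leq3s$. Since $\lambda/k\to\infty$, conditions \eqref{H1}--\eqref{H3} hold for $s_0$ small and $k$ large. From \eqref{carleman}, \eqref{contra} and \eqref{global} we get
\[
e^{2\lambda2^{-N}}\int_{s/2<|x-y|<2s}m\leq k^C\left(e^{2\lambda4^N}e^{-E}+e^{2\lambda3^{-N}}\right).
\]
As $2\lambda4^N=E/2$, this proves \eqref{three} with $\theta=4^{-N-1}(2^{-N}-3^{-N})$.

Now fix $\gamma'\in(\gamma,\gamma_0)$ and a $\gamma'$-small ball $B\subset\Omega_j$. Bounded Lipschitz domains have the Harnack chain property \cite{JK}, which we use in the following form. There is $C_*$ such that, if $0<\delta<1/2$ and $x\in\Omega_j$ satisfies $\dist(x,\partial\Omega_j)\geq\delta$, then there are balls $B(y_i,s_i)$, $0\leq i\leq I\leq C_*\log(1/\delta)$, with $B(y_0,s_0')\subset B$ for the first radius $s_0'$, with $y_I=x$, and with all radii in $[\delta/C_*,s_0]$. Each ball is contained in the double of the preceding one, and each ball enlarged four times is contained in $\Omega_j$.

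Take $\delta=k^{-\kappa}$, where $\kappa\in(0,1)$ is so small that $C_*\kappa\log(1/\theta)\leq(\gamma'-\gamma)/2$. Then $\theta^Ik^{\gamma'}\geq k^{(\gamma+\gamma')/2}$, so \eqref{three} can be iterated along the chain. We obtain
\[
\int_{B(x,\delta/C_*)}m\leq\exp\big(-k^{(\gamma+\gamma')/2}\big).
\]
The set in \eqref{interior} is covered by at most $k^C$ such balls, and the claim follows.

\medskip\noindent$\bullet$ {\bf Step 3: The weights near an accessible point.}

Let $\Omega_j$ be observed, let $x_0=0$ be accessible from $\Omega_j$, and let $\gamma\in(1,\gamma_0)$. In Steps 3--5 we show that some ball centered at $x_0$ is $\gamma$-small. If $x_0\in\partial\Omega$, everything that concerns $\{\sigma<0\}$ is to be omitted.

Choose $\gamma<\gamma_2<\gamma_1<\gamma_0$, and let $\kappa$ be given by \eqref{interior} for the exponent $\gamma_1$. Then choose $\alpha\in(0,1/4)$ such that
\begin{equation}\label{alpha}
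\gamma_2(1-\alpha)>\gamma,\qquad\gamma_2(1+\alpha)<\gamma_1,\qquad3\alpha\gamma_2<\kappa.
\end{equation}
We set $\ell=k^{-\gamma_2}$ and $\tau=\ell^{\alpha-1}$. Thus
\begin{equation}\label{scales}
k\ell\to0,\qquad\tau\ell\to0,\qquad\tau/k^{\gamma}\to\infty,\qquad\tau\leq\ell^{-1-\alpha}=o(k^{\gamma_1}).
\end{equation}
For $\Lambda\geq K\geq1$, we consider the weights $\varphi_\pm$ of \eqref{weights} on
\[
G_+=B_r\cap\{\sigma>\ell/4\},\qquad G_-=B_r\cap\{\sigma<-\ell\}.
\]
The radius $r$ is small compared with $r_0$, and $|\sigma|\leq Cr\leq1$ in $B_r$. The remaining constants will be fixed in the order $r$, $K$, $\eta$, $\Lambda$, independently of $k$.

Both weights have the form $\varphi=\Phi(\sigma)-\tau|x|^2$, and on $G_\pm$ we have
\begin{equation}\label{Phi}
\Phi''=\frac{\alpha\Phi'}{|\sigma|},\qquad|\Phi'''|\leq\frac{2\Phi'}{\sigma^2},\qquad\Phi'\geq\frac\tau2,\qquad|\sigma|\Phi'\geq\frac K8.
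\end{equation}
Since $\nabla\varphi=\Phi'\nabla\sigma-2\tau x$ and $2/3\leq|\nabla\sigma|\leq C$, for small $r$ the function $g$ is comparable to $\Phi'$, and $\nn=\nabla\sigma/|\nabla\sigma|+O(r)$. Using \eqref{convsigma}, we find
\begin{align*}
D^2\varphi(\xi,\xi)&=\Phi''(\nabla\sigma\cdot\xi)^2+\Phi'D^2\sigma(\xi,\xi)-2\tau|\xi|^2\\
&\geq\frac{\Phi'}{|\sigma|}\left(\frac{2\alpha}9(\nn\cdot\xi)^2-(\varepsilon(r)+Cr)|\xi|^2\right).
\end{align*}
Hence \eqref{H2} holds with $d=C_\alpha|\sigma|$, for a suitable constant $C_\alpha$, as soon as $r$ is small.

Let $\chi_0\in C_c^\infty(B_r)$ be equal to $1$ on $B_{r/2}$. We put $\chi_\pm=\chi_0\,\zeta_\pm(\sigma/\ell)$, where all cut-off functions are smooth with values in $[0,1]$ and
\[
\zeta_+=0\text{ on }(-\infty,\tfrac13],\quad\zeta_+=1\text{ on }[\tfrac12,\infty),\qquad
\zeta_-=1\text{ on }(-\infty,-2],\quad\zeta_-=0\text{ on }[-\tfrac32,\infty).
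\]
Where $|\sigma|\leq4\ell$, the function $g$ is comparable to $\Lambda/\ell$ in $G_+$ and to $K/\ell$ in $G_-$. Together with \eqref{dersigma} and \eqref{Phi}, this shows that \eqref{H1} holds for large $k$, with $C_0$ independent of $r$, $K$, $\Lambda$ and $k$.

We now fix $r$ so small that \eqref{H2} holds and $d\leq1/C_1$. Then we fix $K$ so large that $gd\geq C_1$. The last condition in \eqref{H3} holds because $\tau/k\to\infty$. Thus \eqref{carleman} applies on $G_+$ and on $G_-$, with a constant independent of $\Lambda\geq K$.

\medskip\noindent$\bullet$ {\bf Step 4: Estimates on the two sides.}

Let $N_-$, $N_0$ and $N_+$ be the integrals of $e^{-2\tau|x|^2}\EE_\ell$ over the parts of $B_r$ where
\[
-4\ell<\sigma<-2\ell,\qquad|\sigma|\leq2\ell,\qquad\ell<\sigma<4\ell,
\]
respectively. We also put
\[
\mathcal I_\pm=\ell^4\int\chi_\pm^2e^{2\varphi_\pm}\frac gd\,(m_1+g^2m_0),\qquad\epsilon_k=\exp(-\tau r^2/4).
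\]
The constants in $O(\epsilon_k)$ may depend on all the fixed parameters. By \eqref{global},
\begin{equation}\label{lateral}
k^C\int_{|x|\geq r/2}e^{-2\tau|x|^2+o(\tau)}m=O(\epsilon_k).
\end{equation}
Since $\varphi_\pm\leq\Lambda\ell^{-1-\alpha}$, the term with $m_F$ in \eqref{carleman} is also $O(\epsilon_k)$, by \eqref{contra} and \eqref{scales}. Note finally that $g\leq k^C$ on $G_\pm$.

On the negative side we have $\varphi_-\leq-\tau|x|^2$. The support of $\nabla\chi_-$ is contained in the union of $\{-2\ell\leq\sigma\leq-3\ell/2\}$ and $\{|x|\geq r/2\}$. Therefore \eqref{carleman} and \eqref{lateral} give
\begin{equation}\label{Iminus}
\mathcal I_-\leq CN_0+O(\epsilon_k).
\end{equation}
On $B_{r/2}\cap\{-4\ell<\sigma<-2\ell\}$ we have $\chi_-=1$ and $\varphi_-\geq-4K-\tau|x|^2$, while $1/g$ and $d$ are comparable to $\ell$. Using \eqref{lateral} outside $B_{r/2}$, we deduce
\begin{equation}\label{Nminus}
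N_-\leq C_2N_0+O(\epsilon_k),
\end{equation}
with $C_2$ independent of $\Lambda$. In the boundary case $N_-=0$.

On the positive side we split the support of $\nabla\chi_+$ into three parts.
\begin{enumerate}
\item Where $\ell/3\leq\sigma\leq\ell/2$, we have $2\varphi_+\leq\Lambda-2\tau|x|^2$ and $g\leq C\Lambda/\ell$. The contribution to the right-hand side of \eqref{carleman} is at most $C\Lambda^4e^\Lambda\ell^{-4}N_0$.
\item Where $|x|\geq r/2$ and $\sigma\leq\ell^{3\alpha}$, we have $\Phi(\sigma)\leq\Lambda\ell^{-1+2\alpha+3\alpha^2}=o(\tau)$. The contribution is $O(\epsilon_k)$ by \eqref{lateral}.
\item Where $\sigma\geq\ell^{3\alpha}$, the distance to $\partial\Omega_j$ is at least $\ell^{3\alpha}/C\geq k^{-\kappa}$, by \eqref{alpha}. By Step 2 the contribution is at most $k^C\exp(2\Lambda\ell^{-1-\alpha}-k^{\gamma_1})$, which is $O(\epsilon_k)$ by \eqref{scales}.
\end{enumerate}
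It follows that
\begin{equation}\label{Iplus}
\mathcal I_+\leq C\Lambda^4e^\Lambda N_0+O(\epsilon_k).
\end{equation}
On $B_{r/2}\cap\{\ell<\sigma<4\ell\}$ we have $\chi_+=1$, $2\varphi_+\geq2\Lambda-2\tau|x|^2$, $g\geq1/(C\ell)$ and $d\leq C\ell$. Hence
\begin{equation}\label{Nplus}
N_+\leq C_3\Lambda^4e^{-\Lambda}N_0+O(\epsilon_k),
\end{equation}
with $C_3$ independent of $\Lambda$.

\medskip\noindent$\bullet$ {\bf Step 5: Estimate in the layer.}

Since $k\ell\to0$, Proposition \ref{prop:layer} applies for any fixed $\eta$ and all $|y'|<2r$. We multiply \eqref{layer} by $\exp(-2\tau|(y',h(y'))|^2)$. The set $Z(y',4\ell)$ has diameter $O(\ell)$ and $\tau\ell\to0$, so on this set the multiplier differs from $e^{-2\tau|x|^2}$ by a factor between $1/2$ and $2$. We integrate over $|y'|<2r$, apply Fubini's theorem and divide by $\ell^{n-1}$. The points outside $B_r$ are handled by \eqref{lateral}, and the source term by \eqref{contra}. The result is
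\begin{equation}\label{Nzero}
N_0\leq C_4\,\eta\,(N_-+N_0+N_+)+C_4C_\eta N_++O(\epsilon_k),
\end{equation}
where $C_4$ depends only on $n$.

We fix $\eta$ such that $C_4\eta(1+C_2)\leq1/4$. Then we fix $\Lambda\geq K$ such that
\[
C_4(\eta+C_\eta)\,C_3\Lambda^4e^{-\Lambda}\leq1/4.
\]
Inserting \eqref{Nminus} and \eqref{Nplus} in \eqref{Nzero}, we get $N_0\leq N_0/2+O(\epsilon_k)$. Together with \eqref{Iminus} and \eqref{Iplus}, this yields
\[
N_0+\mathcal I_-+\mathcal I_+=O(\epsilon_k).
\]

Choose $r'<r/2$ so small that $K|\sigma|^{1-\alpha}+|x|^2\leq r^2/20$ in $B_{r'}$. Since $(|\sigma|/\ell)^{1-\alpha}=\tau|\sigma|^{1-\alpha}$, each of the functions $\varphi_+$, $\varphi_-$ and $-\tau|x|^2$ is at least $-\tau r^2/20$ in $B_{r'}$, where it is defined. The sets $\{|\sigma|\leq2\ell\}$, $\{\chi_+=1\}$ and $\{\chi_-=1\}$ cover $B_{r'}$. Consequently
\[
\int_{B_{r'}}m\leq k^Ce^{\tau r^2/10}\epsilon_k\leq\exp(-k^\gamma),
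\]
by \eqref{scales}. Thus $B_{r'}$ is $\gamma$-small.

\medskip\noindent$\bullet$ {\bf Step 6: Conclusion.}

Suppose that a point of $S$ is accessible from an observed phase. By Step 5 it has a $\gamma$-small neighborhood for every $\gamma\in(1,\gamma_0)$, so the phase on the other side is observed as well. By Step 1 and the third assertion of Proposition \ref{prop:geom}, all phases are observed.

Fix $\gamma\in(1,\gamma_0)$. By Step 2, every point of $\Omega\setminus S$ has a $\gamma$-small neighborhood. By Step 5 and the second assertion of Proposition \ref{prop:geom}, so does every point of $S\cup\partial\Omega$. Finitely many of these neighborhoods cover $\overline\Omega$, and hence $\int_\Omega m_0\to0$. This contradicts \eqref{contra}, and Theorem \ref{thm:estimate} is proved.\qed

\section{Proofs of Theorem \ref{thm:control} and Corollary \ref{cor:semi}}\label{sec:control}

\subsection{Proof of Theorem \ref{thm:control}}

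In this section $\|\cdot\|$ is the norm of $L^2(\Omega)$. By the usual duality argument \cite{FI}, it suffices to prove that the solutions of \eqref{adjoint} satisfy
\begin{equation}\label{obs}
\|u(T)\|^2\leq C\exp(CT^{-1-\varepsilon})\int_0^T\int_\omega u^2\,dx\,dt.
\end{equation}
The class \eqref{coef} is invariant under translations in time. It is therefore enough to consider $T\leq T_*$ for some $T_*\in(0,1)$, because for larger $T$ we can work on $(T-T_*,T)$. We choose $\gamma_0\in(1,2)$ such that $\gamma_0/(2-\gamma_0)=1+\varepsilon$, and put
\[
k=(16/T)^{1/(2-\gamma_0)},\qquad R=R(T)=k^{\gamma_0}=\frac{k^2T}{16}=(16/T)^{1+\varepsilon}.
\]
Then $k\geq16/T$, and $k\geq k_0$ if $T_*$ is small.

Let $\zeta\in C_c^\infty(0,T)$ be equal to $1$ on $[T/8,7T/8]$, with $0\leq\zeta\leq1$ and $|\zeta'|\leq C/T$. We define
\[
\psi(t)=\frac{k^2}T\Big(t-\frac T2\Big)^2,\qquad v=\zeta e^{-\psi}u.
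\]
Then $v$ solves \eqref{eqv} with $F=\rho\zeta'e^{-\psi}u$ and with $\beta=\psi'$ on $[0,T]$, extended by constants. We have $|\beta|\leq k^2$ and $|\beta'|\leq2k^2/T\leq k^3$, so \eqref{hypv} holds. Moreover, $\psi\leq R/4$ on $[3T/8,5T/8]$ and $\psi\geq9R/4$ on the support of $\zeta'$. By \eqref{dissip},
\[
\|v\|_{L^2(\R\times\Omega)}\geq C^{-1}T^{1/2}e^{-R/4}\|u(T)\|,\qquad\|F\|_{L^2(\R\times\Omega)}\leq CT^{-1/2}e^{-9R/4}\|u(0)\|.
\]
Theorem \ref{thm:estimate} now gives
\[
\|u(T)\|\leq CT^{-1}\left(e^{5R/4}\|u\|_{L^2((0,T)\times\omega)}+e^{-R}\|u(0)\|\right).
\]
We square this inequality and decrease $T_*$ to absorb the factor $CT^{-1}$. For all $T\leq T_*$ we obtain
\begin{equation}\label{step}
e^{-3R}\|u(T)\|^2-e^{-4R}\|u(0)\|^2\leq\int_0^T\int_\omega u^2\,dx\,dt.
\end{equation}

We conclude with the telescoping argument of Miller \cite{Mil}. Let $z=(3/4)^{1/(1+\varepsilon)}$, $t_i=z^iT$ and $R_i=R(t_i-t_{i+1})$, so that $3R_{i+1}=4R_i$. Applied on the interval $(t_{i+1},t_i)$, inequality \eqref{step} reads
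\[
e^{-3R_i}\|u(t_i)\|^2-e^{-3R_{i+1}}\|u(t_{i+1})\|^2\leq\int_{t_{i+1}}^{t_i}\int_\omega u^2\,dx\,dt.
\]
We sum over $i\geq0$ and use that $\|u(t_i)\|$ is bounded. This gives
\[
\|u(T)\|^2\leq e^{3R_0}\int_0^T\int_\omega u^2\,dx\,dt,\qquad R_0=\Big(\frac{16}{(1-z)T}\Big)^{1+\varepsilon},
\]
which is \eqref{obs}.\qed

\subsection{Proof of Corollary \ref{cor:semi}}

We use the standard fixed point method, as in \cite{FI,DOP}. For $w\in L^2((0,T)\times\Omega)$, let
\[
c[w]=\int_0^1\Psi'(\bar y+sw)\,ds.
\]
These potentials are uniformly bounded. By Theorem \ref{thm:control}, there is $R_*$ such that, for every $w$, the problem
\[
\rho\,\pt z-\Div(A\nabla z)+c[w]z=\mathbf 1_\omega f,\qquad z(0)=y_0-\bar y(0),\qquad z(T)=0
\]
has a solution with $\|f\|_{L^2}\leq R_*$. Let $\mathcal K(w)$ be the set of all such $z$; it is nonempty and convex.

By the energy estimate and the Aubin--Lions lemma, all the sets $\mathcal K(w)$ lie in a fixed compact convex subset of $L^2((0,T)\times\Omega)$. If $w_i\to w$ in $L^2$, then $c[w_i]\to c[w]$ boundedly and in measure. Passing to the limit in the equation, we see that $\mathcal K$ has a closed graph. Kakutani's fixed point theorem provides $z\in\mathcal K(z)$. Since $c[z]z=\Psi(\bar y+z)-\Psi(\bar y)$, the function $y=\bar y+z$ solves \eqref{semi} and satisfies $y(T)=\bar y(T)$.\qed

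\begin{thebibliography}{99}

\bibitem{AE} G.~Alessandrini and L.~Escauriaza. Null-controllability of one-dimensional parabolic equations. \emph{ESAIM Control Optim. Calc. Var.}, 14:284--293, 2008.

\bibitem{AEWZ} J.~Apraiz, L.~Escauriaza, G.~Wang, and C.~Zhang. Observability inequalities and measurable sets. \emph{J. Eur. Math. Soc.}, 16:2433--2475, 2014.

\bibitem{BM} L.~Baudouin and A.~Mercado. An inverse problem for Schr\"odinger equations with discontinuous main coefficient. \emph{Appl. Anal.}, 87:1145--1165, 2008.

\bibitem{BMO} L.~Baudouin, A.~Mercado, and A.~Osses. A global Carleman estimate in a transmission wave equation and application to a one-measurement inverse problem. \emph{Inverse Problems}, 23:257--278, 2007.

\bibitem{BDL} A.~Benabdallah, Y.~Dermenjian, and J.~Le Rousseau. Carleman estimates for the one-dimensional heat equation with a discontinuous coefficient and applications to controllability and an inverse problem. \emph{J. Math. Anal. Appl.}, 336:865--887, 2007.

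\bibitem{CW} C.~I. C\^arstea and J.-N. Wang. Propagation of smallness for an elliptic PDE with piecewise Lipschitz coefficients. arXiv:1904.04718.

\bibitem{DFLVW} M.~Di Cristo, E.~Francini, C.-L. Lin, S.~Vessella, and J.-N. Wang. Carleman estimate for second order elliptic equations with Lipschitz leading coefficients and jumps at an interface. \emph{J. Math. Pures Appl.}, 108:163--206, 2017.

\bibitem{DOP} A.~Doubova, A.~Osses, and J.-P. Puel. Exact controllability to trajectories for semilinear heat equations with discontinuous diffusion coefficients. \emph{ESAIM Control Optim. Calc. Var.}, 8:621--661, 2002.

\bibitem{FZ} E.~Fern\'andez-Cara and E.~Zuazua. The cost of approximate controllability for heat equations: the linear case. \emph{Adv. Differential Equations}, 5:465--514, 2000.

\bibitem{FV} E.~Francini and S.~Vessella. Carleman estimates for the parabolic transmission problem and H\"older propagation of smallness across an interface. arXiv:1706.03395.

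\bibitem{FI} A.~V. Fursikov and O.~Yu. Imanuvilov. \emph{Controllability of Evolution Equations}. Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{JK} D.~S. Jerison and C.~E. Kenig. Boundary behavior of harmonic functions in non-tangentially accessible domains. \emph{Adv. Math.}, 46:80--147, 1982.

\bibitem{LL} J.~Le Rousseau and N.~Lerner. Carleman estimates for anisotropic elliptic operators with jumps at an interface. \emph{Anal. PDE}, 6:1601--1648, 2013.

\bibitem{LR1} J.~Le Rousseau and L.~Robbiano. Carleman estimate for elliptic operators with coefficients with jumps at an interface in arbitrary dimension and application to the null controllability of linear parabolic equations. \emph{Arch. Ration. Mech. Anal.}, 195:953--990, 2010.

\bibitem{LR2} J.~Le Rousseau and L.~Robbiano. Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces. \emph{Invent. Math.}, 183:245--336, 2011.

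\bibitem{LebR} G.~Lebeau and L.~Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations}, 20:335--356, 1995.

\bibitem{Lie} G.~M. Lieberman. Regularized distance and its applications. \emph{Pacific J. Math.}, 117:329--352, 1985.

\bibitem{LM} J.-L. Lions and E.~Magenes. \emph{Non-Homogeneous Boundary Value Problems and Applications, Vol.~I}. Springer, 1972.

\bibitem{Mil} L.~Miller. A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 14:1465--1485, 2010.

\bibitem{NLT} H.~V. Ngai, D.~T. Luc, and M.~Th\'era. Approximate convex functions. \emph{J. Nonlinear Convex Anal.}, 1:155--176, 2000.

\end{thebibliography}

\end{document}
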